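\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\qed}{\enspace\vrule height6pt width4pt depth2pt}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{$\qed$\par\bigskip}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Groups of IG-type and the Unit Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketit­le

\begin{abstract}
Let $H$ be a finitely generated torsion-free group that is an extension
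of an abelian group by a finite group $G$. Examples are the torsion-free
groups of fractions of finitely generated monoids of IG-type, and in
particular the structure groups of finite involutive non-degenerate
solutions of the Yang-Baxter equation. By a result of Higman, the group
algebra $K[H]$ has only trivial units if $H$ is poly-infinite cyclic.
Through the work of Gardam and others, the Promislow group is known to
have non-trivial units.

We prove the converse of Higman's result whenever $|G|=2^{i}3^{j}$: if $H$
is not poly-infinite cyclic, then $\Z[H]$ has non-trivial units, and so
does $K[H]$ for every field $K$. For metacyclic $G$ of arbitrary order we
obtain the converse over $\C$ and over all fields of positive
characteristic. For a solution of the Yang-Baxter equation with such a
permutation group, the unit conjecture thus holds precisely when the
solution is a multipermutation solution. This settles the existence
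question in a problem of Dietzel. The units are iterated commutators of
fractions whose denominators cancel, and no machine computation is needed.
\end{abstract}

\section{Introduction}

In \cite{goffa} Goffa and Jespers defined the monoids of IG-type, which
generalize the monoids of I-type of Gateva-Ivanova and Van den Bergh
\cite{gateva}. Both classes were designed to give non-commutative algebras
$K[S]$ with an arithmetic close to that of a polynomial algebra. When $S$
is finitely generated and its group of fractions $SS^{-1}$ is
torsion-free, $K[S]$ is a Noetherian PI-domain, and often a maximal order.
Here we consider a more elementary property of polynomials: every divisor
of a monomial is a monomial. For $K[S]$ this is the unit conjecture for
$SS^{-1}$. We determine exactly when it holds, for a large class of
torsion-free abelian-by-finite groups.

We start with the definitions. Let a finite group $G$ act on a
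cancellative abelian monoid $M$. A submonoid of $M\rtimes G$ of the form
$S=\{(a,\phi(a))\mid a\in M\}$ is of IG-type. It has a group of fractions
inside $MM^{-1}\rtimes G$, obtained by inverting central elements of $S$
\cite[Section 2]{goffa}. If $M$ is free abelian on a finite set $X$ and
$G$ is a group of permutations of $X$, then $S$ is of I-type. Such monoids
correspond to the involutive non-degenerate solutions $(X,r)$ of the
Yang-Baxter equation \cite{gateva,jes}, which we simply call solutions.
The groups $SS^{-1}$ and $\phi(M)$ are the structure group and the
permutation group of the solution. Identifying $x,y\in X$ whenever
$\phi(x)=\phi(y)$ gives a new solution, the retraction. If repeated
retraction ends in a single point, then $(X,r)$ is a multipermutation
solution. The necessity in the following theorem is due to Bachiller,
Ced\'o and Vendramin \cite{bcv}, and the sufficiency to Jespers and
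Okni\'nski \cite{jes}.

\begin{theorem}\label{mp}
The structure group of a finite solution is poly-infinite cyclic if and
only if the solution is a multipermutation solution.
\end{theorem}

A unit of a group ring is trivial if it is a scalar multiple of a group
element. The unit conjecture of Higman and Kaplansky predicted that there
are no other units when the group is torsion-free. We need two positive
results. The first can be found in \cite[Theorem 37.5]{pass}, and the
second is due to Higman \cite{higman}.

\begin{theorem}\label{known}
Let $H$ be a torsion-free polycyclic-by-finite group and $K$ a field.
\begin{enumerate}
\item $K[H]$ is a domain.
\item If $H$ is poly-infinite cyclic, then $K[H]$ has only trivial units.
\end{enumerate}
\end{theorem}

Gardam \cite{gardam} disproved the conjecture over $\F_{2}$ for the
Promislow group
$$P=\gr(g,h\mid h^{-1}g^{2}h=g^{-2},\ g^{-1}h^{2}g=h^{-2}),$$
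an extension of $\Z^{3}$ by a group of order $4$. Non-trivial units for
the same group were then found in all positive characteristics
\cite{murray}, over $\C$ \cite{gardamC}, and very recently over $\Z$ (see
\cite{bm} and the papers cited there). In positive characteristic there
also are counterexamples that are not abelian-by-finite
\cite{gardamC,lm}. As far as we know, however, every abelian-by-finite
counterexample found so far contains $P$. Acri, Lutowski and Vendramin
\cite{alv} listed eight solutions of size $8$ that are not
multipermutation solutions and whose structure groups do not contain $P$.
Dietzel \cite{dietzel} showed that these groups lack the unique product
property, and asked whether their group algebras have non-trivial units.

Our main result (Theorem~\ref{main}) concerns all finitely generated
torsion-free groups $H$ with an abelian normal subgroup of index
$2^{i}3^{j}$. It says that, over $\Z$ and over every field, the unit
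conjecture holds for $H$ if and only if $H$ is poly-infinite cyclic.
Theorem~\ref{meta} gives the same criterion, over suitable fields, when
the finite quotient is metacyclic of any order. Nothing new is claimed for
$P$ itself. Example~\ref{many} shows that the main result cannot be
reduced to any finite list of counterexamples. The case of an arbitrary
finite quotient remains open.

We work in the division ring of fractions of $K[H]$. That units of $K[P]$
split into simple factors after localization was observed by Craven and
Pappas \cite{cp}. We go in the other direction, and use the classical
principle that a commutator is close to $1$ as soon as one of its entries
is. In Section 2 this becomes a set of rules for cancelling denominators.
In Section 3 we show that, if $H$ as in the main result has trivial
center, then one fixed denominator suffices to produce elements congruent
to $1$ modulo any binomial. In Section 4 this last denominator is removed.

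\section{Commutators and Denominators}

Throughout, $K$ is a field and $H$ is a finitely generated torsion-free
abelian-by-finite group. We write $[u,v]=uvu^{-1}v^{-1}$, and $\gr(X)$ for
the group generated by $X$. Let $A$ be the centralizer of an abelian
normal subgroup of finite index in $H$. It is torsion-free and
central-by-finite, and hence abelian by Schur's theorem. It does not
depend on the chosen subgroup, and $G=H/A$ acts faithfully on $A$ by
conjugation. We call $G$ the holonomy group of $H$ and put $n=|G|$. The
holonomy group of a subgroup of $H$ is a section of $G$. For a subgroup
$F$ of $G$, the group of fixed points of $F$ in $A$ is denoted by $A^{F}$.
In this section and the next we assume that $n>1$.

Choose representatives $t_{\sigma}\in H$ of the elements $\sigma\in G$,
with $t_{1}=1$, and let $L$ be the field of fractions of $K[A]$. For a
subgroup $F$ of $G$ put
$$R_{F}=\bigoplus_{\sigma\in F}K[A]t_{\sigma},\qquad
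D_{F}=\bigoplus_{\sigma\in F}Lt_{\sigma}.$$
So $R_{G}=K[H]$. By Theorem~\ref{known}, $D_{F}$ is a division ring. Its
center is $L^{F}$. We write $D=D_{G}$. For $u\in D$, let $u_{\sigma}$ be
its component in $Lt_{\sigma}$ and let
$\supp(u)=\{\sigma\mid u_{\sigma}\neq0\}$. We say that $u$ is
\emph{$F$-full} if $\supp(u)=\supp(u^{-1})=F$.

Two elements $b,c$ of a free abelian group $B$ of finite rank are
independent if $\gr(b,c)$ has rank two. In that case $f(b)$ and $f'(c)$
are coprime in the unique factorization domain $K[B]$, for all non-zero
polynomials $f,f'$. Indeed, up to a unit, a divisor of $f(b)$ is a
polynomial in a generator of the maximal cyclic subgroup containing $b$.

\begin{lemma}\label{generic}
There exists $a_{*}\in A$ such that the elements $\sigma(a_{*})$,
$\sigma\in G$, are pairwise independent.
\end{lemma}
\begin{proof}
No $\sigma\in G$ inverts all of $A$. Otherwise $t_{\sigma}^{2}\in A$ would
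be both fixed and inverted by $\sigma$, and $t_{\sigma}$ would have order
two. Hence, for $\sigma\neq1$, the two subgroups of $A$ defined by
$\sigma(a)=a$ and by $\sigma(a)=a^{-1}$ have smaller rank than $A$. Take
$a_{*}$ outside all of these. It has the required property, because the
only possible rational eigenvalues of $\sigma$ are $\pm1$.
\end{proof}

Put
$$\chi(t)=1+t+\cdots+t^{n},\qquad \eta=\chi(a_{*}),\qquad
\eta_{\sigma}=\sigma(\eta).$$
The $\eta_{\sigma}$ are pairwise coprime non-units of $K[A]$. So they form
a basis of a free abelian subgroup $E$ of $L^{*}$. To a formal sum
$f=\sum c_{z}z$ in the group algebra $L[E]$ we associate the values
$f(k)=\sum c_{z}z^{k}\in L$, for $k\in\Z$. Put $\kappa=n^{6n}$.

\begin{lemma}\label{vandermonde}
Given at most $2n$ non-zero elements of $L[E]$, each with at most $n^{3}$
terms, there exists $k$ with $0\leq k<\kappa$ at which all of them have a
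non-zero value.
\end{lemma}
\begin{proof}
As $L[E]$ is a domain, their product is non-zero, and it has at most
$\kappa$ terms. By the Vandermonde determinant it cannot vanish at all of
$0,\ldots,\kappa-1$. Evaluation at $k$ is multiplicative, so the result
follows.
\end{proof}

The next lemma will guarantee that our commutators never collapse.

\begin{lemma}\label{full}
Let $F$ be a non-trivial subgroup of $G$.
\begin{enumerate}
\item There is an $F$-full element $s_{F}$ that is a product of elements
$\chi(h)^{\pm1}$, with $1\neq h\in H$ and $hA\in F$.
\item If $u\in D_{F}$ is not central in $D_{F}$, then
$\gamma u\gamma^{-1}$ is $F$-full for some $\gamma$ of the form
$s_{F}\eta^{k}$ or $s_{F}\eta^{k}s_{F}$, with $0\leq k<\kappa$.
\item If $u$ and $v$ are $F$-full, then so is $[u,\eta^{k}v\eta^{-k}]$ for
some $k$ with $0\leq k<\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For non-zero $u,v\in D_{F}$ and $\rho\in F$ we have
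$$(u\,\eta^{k}v\eta^{-k})_{\rho}
=\sum_{\sigma\tau=\rho}(\eta_{\sigma}/\eta_{\rho})^{k}u_{\sigma}v_{\tau},
\qquad
(\eta^{k}v^{-1}\eta^{-k}u^{-1})_{\rho}
=\sum_{\sigma\tau=\rho}(\eta_{1}/\eta_{\sigma})^{k}
(v^{-1})_{\sigma}(u^{-1})_{\tau}.$$
In each sum the bases of the $k$-th powers are distinct. By
Lemma~\ref{vandermonde}, for some $k$ the element $u\eta^{k}v\eta^{-k}$
has support $\supp(u)\supp(v)$ and its inverse has support
$\supp(v^{-1})\supp(u^{-1})$. Now let $g=t_{\sigma}$, with
$1\neq\sigma\in F$, and let $e=n+1$. Then
$$\chi(g)^{-1}=(1-g^{en})^{-1}(1-g)(1+g^{e}+\cdots+g^{e(n-1)}).$$
As $g$ has infinite order and $g^{en}\in A$, the supports of both
$\chi(g)$ and $\chi(g)^{-1}$ contain $1$ and $\sigma$. So a product of
suitable elements $\eta^{k}\chi(t_{\sigma})\eta^{-k}$, one for each
$\sigma\neq1$ in $F$, is $F$-full.

(2) Write $s=s_{F}$. Suppose first that $u\notin L$. The
$\rho$-component of $s\eta^{k}u\eta^{-k}s^{-1}$ is
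$$\sum_{\sigma_{1}\sigma_{2}\sigma_{3}=\rho}
(\eta_{\sigma_{1}}/\eta_{\sigma_{1}\sigma_{2}})^{k}\,
s_{\sigma_{1}}u_{\sigma_{2}}(s^{-1})_{\sigma_{3}}.$$
There is a non-zero term with $\sigma_{2}\neq1$, and its base occurs in no
other term. The same holds for $u^{-1}$, so Lemma~\ref{vandermonde}
applies. Next suppose that $u\in L$. If $u'=sus^{-1}$ were in $L$, then
$su=u's$ would give $\sigma(u)=u'$ for all $\sigma\in F$, and $u$ would be
central. Hence the first case applies to $u'$.

(3) The $\rho$-component of the commutator is
$$\sum_{\sigma_{1}\sigma_{2}\sigma_{3}\sigma_{4}=\rho}
\left(\frac{\eta_{\sigma_{1}}\,\eta_{\sigma_{1}\sigma_{2}\sigma_{3}}}
{\eta_{\sigma_{1}\sigma_{2}}\,\eta_{\rho}}\right)^{k}
u_{\sigma_{1}}v_{\sigma_{2}}(u^{-1})_{\sigma_{3}}(v^{-1})_{\sigma_{4}}.$$
All terms are non-zero. For $\tau\in F$ with $\tau\neq\rho$, the base
$\eta_{\tau}^{2}/\eta_{\rho}^{2}$ occurs exactly once, namely when
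$\sigma_{1}=\sigma_{1}\sigma_{2}\sigma_{3}=\tau$ and
$\sigma_{1}\sigma_{2}=\rho$. In the $\rho$-component of the inverse
commutator the bases are
$\eta_{1}\eta_{\sigma_{1}\sigma_{2}}/
(\eta_{\sigma_{1}}\eta_{\sigma_{1}\sigma_{2}\sigma_{3}})$, and for
$\tau\neq1$ the base $\eta_{1}^{2}/\eta_{\tau}^{2}$ occurs exactly once.
Again Lemma~\ref{vandermonde} applies.
\end{proof}

For $1\neq a\in A$ and a subgroup $F$ of $G$, put
$$[a]_{F}=\prod_{\sigma\in F}(1-\sigma(a)),\qquad
\chi_{G}(a)=\prod_{\sigma\in G}\chi(\sigma(a)).$$
We agree that $[1]_{F}=1$. A finite product of elements $[a]_{G}$ is called
a \emph{binomial product}, and a finite product of elements $\chi_{G}(a)$
a \emph{$\chi$-product}. These are non-zero central elements of $K[H]$.
Since $\chi_{G}(a)$ divides $[a^{n+1}]_{G}$, every $\chi$-product divides
a binomial product.

We have $\chi(t^{n})\equiv\chi(t)$ modulo $t^{n+1}-1$, so $\chi(t)$
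divides $\chi(t^{n})$ in $\Z[t]$. Therefore
$\chi_{G}(h^{n})\chi(h)^{-1}\in R_{F}$ if $h\neq1$ and $hA\in F$. Hence
there is a $\chi$-product $\eps_{0}$ with $\eps_{0}\gamma^{\pm1}\in R_{F}$,
for every non-trivial $F$ and each of the finitely many elements
$$\gamma=\eta^{k},\quad s_{F}\eta^{k},\quad s_{F}\eta^{k}s_{F}
\qquad(0\leq k<\kappa).$$
We fix $\eps=\eps_{0}^{2}$. For these $\gamma$ and every
$R_{F}$-subbimodule $I$ of $D_{F}$,
\begin{equation}\label{cost}
\gamma I\gamma^{-1}\subseteq\eps^{-1}I.
\end{equation}

Let $\mathcal{N}_{F}$ be the monoid of the non-zero elements
$\alpha\in K[A]$ for which the ideal $\alpha K[A]$ is $F$-invariant. These
elements satisfy $\alpha R_{F}=R_{F}\alpha$.

\begin{definition}
Let $F$ be a non-trivial subgroup of $G$ and let
$\alpha,\beta\in\mathcal{N}_{F}$. A non-zero element $u\in D_{F}$ has type
$(\alpha,\beta)$ if both $u-1$ and $u^{-1}-1$ belong to
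$\alpha\beta^{-1}R_{F}$. The pair $(\alpha,\beta)$ is $F$-admissible if
there exists an $F$-full element of type $(\eps\alpha,\beta)$.
\end{definition}

If $u$ has type $(\alpha,\beta)$, then $u^{\pm1}\in\beta^{-1}R_{F}$. In
particular, $K[H]$ has a non-trivial unit as soon as $(1,1)$ is
$G$-admissible. The extra factor $\eps$ in the definition pays for the
conjugation in part (3) of Lemma~\ref{full}.

\begin{proposition}\label{rules}
Let $F$ be a non-trivial subgroup of $G$. The following rules hold for
pairs of elements of $\mathcal{N}_{F}$.
\begin{enumerate}
\item[{\rm(R1)}] The pair $(1,\eps^{2})$ is $F$-admissible. If a
non-central element of $D_{F}$ has type $(\alpha,\beta)$, then
$(\alpha,\eps^{2}\beta)$ is $F$-admissible. This applies in particular if
$(\alpha,\beta)$ is $N$-admissible for a non-trivial subgroup $N$ of $F$.
\item[{\rm(R2)}] If $(\alpha,\beta)$ is $F$-admissible and
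$\alpha\beta^{-1}\in\alpha'\beta'^{-1}K[A]$, then $(\alpha',\beta')$ is
$F$-admissible.
\item[{\rm(R3)}] If $(\alpha,\beta)$ and $(\alpha',\beta')$ are
$F$-admissible, then so is $(\alpha\alpha',\beta^{2}\beta'^{2})$.
\item[{\rm(R4)}] If $(\alpha_{1},\beta),\ldots,(\alpha_{r},\beta)$ are
$F$-admissible, then so is $(\alpha_{1}\cdots\alpha_{r},\beta^{4^{r}})$.
\end{enumerate}
\end{proposition}
\begin{proof}
The element $s_{F}$ has type $(\eps,\eps^{2})$. By Lemma~\ref{full} and
(\ref{cost}), a non-central element of type $(\alpha,\beta)$ has an
$F$-full conjugate of type $(\alpha,\eps\beta)$, that is, of type
$(\eps\alpha,\eps^{2}\beta)$. An $N$-full element does not lie in $L$, so
it is not central in $D_{F}$. This proves (R1), and (R2) is clear.

For (R3), take $F$-full elements $u$ and $v$ of types $(\eps\alpha,\beta)$
and $(\eps\alpha',\beta')$. Choose $w=\eta^{k}v\eta^{-k}$ as in
Lemma~\ref{full}, so that $[u,w]$ is $F$-full. By (\ref{cost}), $w$ has
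type $(\alpha',\beta')$. Hence
$$[u,w]-1=\big((u-1)(w-1)-(w-1)(u-1)\big)u^{-1}w^{-1}
\in\eps\alpha\alpha'\beta^{-2}\beta'^{-2}R_{F}.$$
The same holds for $[u,w]^{-1}=[w,u]$. Finally, (R4) follows from (R2) and
(R3) by induction on $r$.
\end{proof}

Rule (R2) allows us to replace $\alpha$ by a divisor, to replace $\beta$
by a multiple, and to insert or cancel common factors. We often use it
without comment.

\section{Congruences modulo Binomials}

In this section we construct admissible pairs $([a]_{F},\beta)$ in which
$\beta$ depends on $a$ only through the norm
$$\nu_{F}(a)=\prod_{\sigma\in F}\sigma(a)\in A^{F}.$$
They come from non-solvable subgroups of $D^{*}$ that become solvable
modulo $1-a$. We will use the following standard fact.

\begin{lemma}\label{solv}
A solvable-by-finite subgroup of $D^{*}$ is abelian-by-finite.
\end{lemma}
\begin{proof}
The ring $D$ embeds in a matrix ring over a field. By the
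Lie-Kolchin-Mal'cev theorem \cite{wehr}, some subgroup of finite index is
triangularizable over the algebraic closure. If $w$ is a commutator of two
of its elements, then $w-1$ is a nilpotent element of the division ring
$D$. So $w=1$.
\end{proof}

\begin{lemma}\label{key}
Let $\ell\in\{2,3\}$. There exists an integer $m_{0}$ such that the
following holds for all $g\in H$ and $a\in A$ for which $a$ commutes with
$g^{\ell}$ but not with $g$. Put $H'=\gr(g,a)$, $a_{i}=g^{i}ag^{-i}$ and
$$q=\prod_{k=-1}^{1}\big(1-(ga^{k})^{\ell}\big),\qquad
\mu=\prod_{i=0}^{\ell-1}(1-a_{i}),$$
except that $\mu=1-a$ if $a_{1}=a^{-1}$. Then $q$ is a non-zero central
element of $K[H']$, and there exists $w\in D^{*}$ that does not centralize
$H'$ and satisfies
$$q^{m_{0}}(w^{\pm1}-1)\in\mu K[H'].$$
\end{lemma}
\begin{proof}
Put $x=g^{\ell}$. The group $A'=\gr(x,a_{0},\ldots,a_{\ell-1})$ is free
abelian and normal of index $\ell$ in $H'$, and $g$ induces an
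automorphism of order $\ell$ on it. Hence the division ring of fractions
$D'\subseteq D$ of $K[H']$ has dimension $\ell^{2}$ over its center. The
elements $(ga^{k})^{\ell}=(a_{0}\cdots a_{\ell-1})^{k}x$ are non-trivial
and central in $H'$. So $q$ is non-zero and central. No non-trivial power
of $a$ is central, and thus $q$ and $1-a$ are coprime in $K[A']$. For
$O=K[A'][q^{-1}]$ this gives
\begin{equation}\label{contract}
K[A']\cap(1-a)O=(1-a)K[A'].
\end{equation}

The ring $K[H'][q^{-1}]$ is a free right $O$-module with basis
$e_{i}=g^{i}$, $0\leq i<\ell$. Left multiplication represents it
faithfully by $\ell\times\ell$ matrices over $O$, and central elements act
as scalar matrices. We have $a_{j}e_{i}=e_{i}a_{j-i}$. Let $\overline{M}$
be the reduction of this module to $\overline{O}=O/(1-a)O$. On
$\overline{M}$ the element $a_{j}$ is diagonal and fixes $e_{j}$. Note that
$s=1-g$ and $1-ga^{\pm1}$ are invertible in $K[H'][q^{-1}]$, because each
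of them divides one of the three factors of $q$.

We claim that there exist $y,y'\in D'$, with
$y^{\pm1},y'^{\pm1}\in q^{-1}K[H']$, such that
\begin{enumerate}
\item[(a)] $y$ and $y'$ are upper triangular in a common basis of
$\overline{M}$,
\item[(b)] no positive power of $y$ or of $y'$ is central in $D'$,
\item[(c)] $yy'\neq y'y$.
\end{enumerate}

First let $\ell=2$. Put
$$u=s^{-1}(1-ga)=(1-x)^{-1}\big((1-xa)+(1-a_{1})g\big),\qquad
y=a,\qquad y'=uau^{-1}.$$
On $\overline{M}$ we have $ue_{0}=e_{0}$. This gives (a), and (b) is
clear. If $y'$ commuted with $a$, then it would lie in the field of
fractions of $K[A']$. Both coefficients of $u$ are non-zero, so $ua=y'u$
would give $a_{0}=y'=a_{1}$. This proves (c).

Now let $\ell=3$. Put
$$v=(1-ga_{0})a_{1}=a_{1}(1-a_{2}g),\qquad y=s^{-1}v,$$
and define $v'$ and $y'$ in the same way with $a^{-1}$ in place of $a$.
The first expression for $v$ shows that $ye_{0}=e_{0}a_{1}$ on
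$\overline{M}$. The second one gives
$$sys^{-1}=a_{1}\big(1+(1-a_{2})gs^{-1}\big).$$
The image of $1-a_{2}$ on $\overline{M}$ lies in
$U=e_{0}\overline{O}+e_{1}\overline{O}$. So $sys^{-1}$ preserves $U$ and
acts on $\overline{M}/U$ as the scalar $a_{2}$. Moreover
$se_{0}=e_{0}-e_{1}\in U$. Hence $y$ is upper triangular in the basis
$e_{0},\,s^{-1}e_{1},\,s^{-1}e_{2}$, with first diagonal entry $a_{1}$ and
last diagonal entry $a_{2}$. The same holds for $y'$, with entries
$a_{1}^{-1}$ and $a_{2}^{-1}$. This proves (a).

Suppose that $y^{k}$ or $y'^{k}$ is central, with $k>0$. Then
$a_{1}^{k}=a_{2}^{k}$ in $\overline{O}$. By (\ref{contract}),
$(a_{1}a_{2}^{-1})^{k}=a_{0}^{j}$ for some $j\in\Z$. If $\sigma$ denotes
the action of $g$ on $A'\otimes\Q$, this says that $j/k$ is an eigenvalue
of $\sigma-\sigma^{2}$. As $\sigma^{3}=1$, the only possible eigenvalues
are $0$ and $\pm\sqrt{-3}$. So $j=0$ and $a_{1}=a_{2}$, a contradiction.
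This proves (b).

Since $s^{-1}=(1-x)^{-1}(1+g+g^{2})$, the elements $y$ and $y'$ commute
only if $v(1+g+g^{2})v'=v'(1+g+g^{2})v$. The coefficients of $g^{2}$ on
the two sides are
$$a_{1}a_{0}^{-1}(2-a_{2}-a_{2}^{-1})\qquad\text{and}\qquad
a_{0}a_{1}^{-1}(2-a_{2}-a_{2}^{-1}).$$
These are different. So (c) holds and the claim is proved.

Next we show that $\gr(y,y')$ is not solvable. Otherwise, by
Lemma~\ref{solv}, $y^{k}$ and $y'^{k}$ commute for some $k>0$. As $\ell$
is prime, the centralizer of a non-central element of $D'$ is a maximal
subfield. Because of (b), $y^{k}$ and $y'^{k}$ then have the same
centralizer. This field contains $y$ and $y'$, in contradiction with (c).

Let $W$ be the third derived subgroup of the free group of rank two.
Evaluate the words of $W$ at two generic invertible $\ell\times\ell$
matrices. The off-diagonal entries and the differences of diagonal entries
of the results generate an ideal in the coordinate ring of
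$GL_{\ell}\times GL_{\ell}$ over $K$. This ring is Noetherian, so the
words in a finite subset $W_{0}$ of $W$ already yield the same ideal. Let
$m_{0}$ be their maximal length. It does not depend on $g$ or $a$. If all
words of $W_{0}$ had central values at $(y,y')$, then all words of $W$
would have scalar values, and $\gr(y,y')$ would be solvable. So some word
of $W_{0}$ has a value $w$ that is not central in $D'$.

The group of invertible upper triangular matrices of size at most $3$ over
a commutative ring has trivial third derived subgroup. Hence, by (a), $w$
acts as the identity on $\overline{M}$. Write
$q^{m_{0}}(w-1)=\sum_{j=0}^{\ell-1}c_{j}g^{j}$, with $c_{j}\in K[A']$. Up
to factors $x$, the entries of the matrix of this element are all the
conjugates $g^{-i}c_{j}g^{i}$. By (\ref{contract}) they are divisible by
$1-a$. So each $c_{j}$ is divisible by each $1-a_{i}$. The elements
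$a_{0},\ldots,a_{\ell-1}$ are pairwise independent, unless $\ell=2$ and
$a_{1}=a^{-1}$. In both cases $\mu$ divides $c_{j}$. The same argument
applies to $w^{-1}$.
\end{proof}

Let $F$ be a subgroup of $G$. An \emph{$F$-map} is a map
$\psi:A\rightarrow A$ of the form $\psi(a)=c\,\nu_{F}(a)^{k}$, with fixed
$c\in A$ and $k\in\Z$. It is \emph{special} if $c\in A^{F}$, and then its
values lie in $A^{F}$. An \emph{$F$-denominator} is a function of the form
$$\beta(a)=\beta_{0}\,[\psi_{1}(a)]_{F}\cdots[\psi_{r}(a)]_{F},$$
where $\beta_{0}$ is a fixed binomial product and the $\psi_{j}$ are
$F$-maps. It is special if all $\psi_{j}$ are special. A product of
(special) $F$-denominators is again a (special) $F$-denominator.

\begin{lemma}\label{cyclic}
Let $F$ be a cyclic subgroup of $G$ and $N$ a subgroup of index
$\ell\in\{2,3\}$ in $F$. There is a special $F$-denominator $\beta$ such
that $([a]_{F},\beta(a))$ is $F$-admissible for all $a\in A^{N}$.
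\end{lemma}
\begin{proof}
Let $d=|F|$ and $g=t_{\sigma}$, where $\sigma$ generates $F$. If
$a\in A^{F}$, then $[a]_{F}$ divides $[a^{d}]_{F}=[\nu_{F}(a)]_{F}$. So
$([a]_{F},\eps^{2}[\nu_{F}(a)]_{F})$ is $F$-admissible, by (R1) and (R2).

Suppose that $a\in A^{N}\setminus A^{F}$, and apply Lemma~\ref{key} to $g$
and $a$. The maps
$$\psi_{k}(a)=(ga^{k})^{d}=g^{d}\,\nu_{F}(a)^{k}\qquad(k=-1,0,1)$$
are special $F$-maps that never take the value $1$. The element $q$
divides $\prod_{k}(1-\psi_{k}(a))$, which in turn divides
$\beta'(a)=\prod_{k}[\psi_{k}(a)]_{F}$. Also $\mu\in\mathcal{N}_{F}$.
Hence $w$ is a non-central element of $D_{F}$ of type
$(\mu,\beta'(a)^{m_{0}})$. As $[a]_{F}$ divides $\mu^{d}$, rules (R1) and
(R4) show that $([a]_{F},(\eps^{2}\beta'(a)^{m_{0}})^{4^{d}})$ is
$F$-admissible.

It remains to multiply the denominators found in the two cases, and to
replace $\eps$ by a binomial product that it divides.
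\end{proof}

\begin{proposition}\label{induction}
Let $F$ be a non-trivial subgroup of $G$ of order $2^{i}3^{j}$. There is
an $F$-denominator $\beta$, special if $F$ is cyclic, such that
$([a]_{F},\beta(a))$ is $F$-admissible for all $a\in A$.
\end{proposition}
\begin{proof}
We use induction on $|F|$. Let $C$ be a non-trivial proper subgroup of
$F$, and let $\Psi_{C}$ be the finite set of $C$-maps that occur in the
denominator given by the induction hypothesis. The element $[a]_{F}$
divides $\prod_{\tau\in F}[\tau(a)]_{C}$, and $[b]_{C}$ divides $[b]_{F}$
for every $b\in A$. Apply (R4) for $C$ and then (R1). We get a binomial
product $\beta_{C}$ and an integer $m_{C}$ such that
\begin{equation}\label{sub}
\Big([a]_{F},\ \Big(\beta_{C}\prod_{\psi\in\Psi_{C}}\prod_{\tau\in F}
[\psi(\tau(a))]_{F}\Big)^{m_{C}}\Big)
\quad\text{is $F$-admissible for all }a\in A.
\end{equation}

By Burnside's theorem $F$ is solvable. So it has a normal subgroup $N$ of
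index $2$ or $3$. If $N$ is trivial, then Lemma~\ref{cyclic} gives the
result. Assume that $N$ is not trivial, and let $b_{1},\ldots,b_{r}$ be the
maps $a\mapsto\psi(\tau(a))$, with $\psi\in\Psi_{N}$ and $\tau\in F$. Each
of them has the form
$$b(a)=c\,\nu_{N}(\tau(a))^{k}.$$
We claim that for each such $b$ there is an $F$-denominator $\beta_{b}$,
special if $F$ is cyclic, such that $([b(a)]_{F},\beta_{b}(a))$ is
$F$-admissible for all $a\in A$.

If $F$ is cyclic, then so is $N$, and the maps in $\Psi_{N}$ are special.
Thus $b(a)\in A^{N}$, and Lemma~\ref{cyclic} applies to $b(a)$. Since
$\nu_{F}(b(a))=\nu_{F}(c)\,\nu_{F}(a)^{k|N|}$, the composition
$\psi\circ b$ is a special $F$-map for every special $F$-map $\psi$. The
claim follows in this case.

If $F$ is not cyclic, choose a cyclic subgroup $C$ with $F=CN$. It is
proper and non-trivial, so we may apply (\ref{sub}) to $b(a)$. Note that
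$\nu_{C}(\nu_{N}(a))=\nu_{F}(a)^{|C\cap N|}$. As $N$ is normal in $F$, we
get for every $\rho\in F$ that
$$\nu_{C}\big(\rho(b(a))\big)
=\nu_{C}(\rho(c))\;\nu_{C}\big(\nu_{N}(\rho\tau(a))\big)^{k}
=\nu_{C}(\rho(c))\;\nu_{F}(a)^{k|C\cap N|}.$$
Hence $\psi\circ\rho\circ b$ is an $F$-map for every $\psi\in\Psi_{C}$.
This proves the claim.

By the claim and (R4), there is an $F$-denominator $\beta'$, special if
$F$ is cyclic, such that
$$\big(([b_{1}(a)]_{F}\cdots[b_{r}(a)]_{F})^{2m_{N}},\ \beta'(a)\big)$$
is $F$-admissible for all $a$. Apply (R3) to this pair and to the pair
(\ref{sub}) for the subgroup $N$. The factors $[b_{j}(a)]_{F}$ cancel, and
so $([a]_{F},\,\beta_{N}^{2m_{N}}\beta'(a)^{2})$ is $F$-admissible.
\end{proof}

If $A^{G}=\{1\}$, then $\nu_{G}$ is trivial and all $G$-maps are constant.
This has the following consequence.

\begin{corollary}\label{fixed}
Suppose that $|G|=2^{i}3^{j}$ and $A^{G}=\{1\}$. There exists a single
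binomial product $\beta$ such that $([a]_{G},\beta)$ is $G$-admissible for
all $a\in A$.
\end{corollary}

\section{Units and Poly-infinite Cyclic Groups}

In characteristic $p$, Corollary~\ref{fixed} yields a unit at once.
Indeed, $[a^{p^{k}}]_{G}=[a]_{G}^{p^{k}}$, so (R4) gives admissible pairs
$(\beta^{p^{k}},\beta^{m})$ with $m$ independent of $k$. (The Frobenius
map also underlies the units in \cite{murray}.) To cover all fields we
argue differently. We replace $\beta$ by each of many different
denominators of bounded multiplicity, and let these cancel one another in
a balanced commutator.

For this we use an expanding endomorphism of $H$, as in \cite{es}. Put
$e=n+1$ and write $t_{\sigma}t_{\tau}=c_{\sigma,\tau}t_{\sigma\tau}$. As
$n$ annihilates $H^{2}(G,A)$, there are $b_{\sigma}\in A$ with
$c_{\sigma,\tau}^{n}=b_{\sigma}\,\sigma(b_{\tau})\,b_{\sigma\tau}^{-1}$.
Then
$$\theta(at_{\sigma})=a^{e}b_{\sigma}t_{\sigma}$$
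defines an injective endomorphism of $H$ with $\theta(a)=a^{e}$ for
$a\in A$. It extends to an injective endomorphism of $D$ that maps $K[H]$
and each $Lt_{\sigma}$ into itself. In particular it maps $G$-full
elements to $G$-full elements.

\begin{proposition}\label{unit}
Suppose that $H\neq\{1\}$, $|G|=2^{i}3^{j}$ and $A^{G}=\{1\}$. Then $K[H]$
has a non-trivial unit.
\end{proposition}
\begin{proof}
The assumptions imply that $n>1$. In this proof admissible means
$G$-admissible. Let $\beta$ be as in Corollary~\ref{fixed}. After
replacing it by a multiple we may assume that $\eps$ divides $\beta$.
Write $\beta=(1-b_{1})\cdots(1-b_{d})$, with $1\neq b_{i}\in A$.

We first find a $\chi$-product $\delta$ such that $(\beta,\delta)$ is
admissible. For $I\subseteq\{1,\ldots,d\}$ put $b_{I}=\prod_{i\in I}b_{i}$,
and let $B$ be the set of these elements. Choose $c\in A$ such that the
elements $\sigma(cb)$, for $(\sigma,b)\in G\times B$, are pairwise
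independent. This is possible. Indeed, in additive notation we need
finitely many polynomial functions $c\mapsto\sigma(c+b)\wedge\sigma'(c+b')$
to be non-zero at $c$, and none of them vanishes identically. For
$\sigma\neq\sigma'$ the quadratic part is non-zero at $a_{*}$. For
$\sigma=\sigma'$ and $b\neq b'$ one uses that $A$ has rank at least two.
Put
$$z_{+}=\prod_{|I|\text{ even}}\chi(cb_{I}),\qquad
z_{-}=\prod_{|I|\text{ odd}}\chi(cb_{I}),\qquad z=z_{+}/z_{-}.$$
If $c,b_{1},\ldots,b_{d}$ are regarded as indeterminates, then
$z_{+}-z_{-}$ vanishes when any $b_{i}$ is put equal to $1$. Hence $\beta$
divides $z_{+}-z_{-}$, and $z$ has type $(\beta,\prod_{I}\chi_{G}(cb_{I}))$.
Moreover $z=\prod_{b\in B}\chi(cb)^{k_{b}}$, where $\sum k_{b}b$ is the
non-zero element $\prod(1-b_{i})$ of $\Z[A]$. The elements
$\chi(\sigma(cb))$ are pairwise coprime non-units, so $z$ is not fixed by
$G$. By (R1) we may take $\delta=\eps^{2}\prod_{I}\chi_{G}(cb_{I})$.

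Write $\delta=\chi_{G}(c_{1})\cdots\chi_{G}(c_{s})$ and put
$\delta_{j}=\theta^{j}(\delta)$ for $j\geq0$. Because
$$\chi(t)\chi(t^{e})\cdots\chi(t^{e^{r-1}})=\frac{1-t^{e^{r}}}{1-t},$$
the element $\Delta_{r}=\delta_{0}\delta_{1}\cdots\delta_{r-1}$ divides
$[c_{1}^{e^{r}}]_{G}\cdots[c_{s}^{e^{r}}]_{G}$. With $m_{1}=4^{s}$,
Corollary~\ref{fixed} and (R4) show that
\begin{equation}\label{first}
(\Delta_{r},\beta^{m_{1}})\quad\text{is admissible for all }r\geq1.
\end{equation}
Again by (R4), there are an integer $m_{2}$ and a $G$-full element $u$ of
type $(\beta^{2m_{1}+1},\delta^{m_{2}})$. Now $\beta$ divides
$\theta^{j}(\beta)$ and $\eps$ divides $\beta$. So the $G$-full element
$\theta^{j}(u)$ has type $(\eps\beta^{2m_{1}},\delta_{j}^{m_{2}})$. Thus
\begin{equation}\label{second}
(\beta^{2m_{1}},\delta_{j}^{m_{2}})\quad\text{is admissible for all }j\geq0.
\end{equation}
Apply (R3) to (\ref{first}) and (\ref{second}), and put $m=2m_{2}$. It
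follows that $(\Delta_{r},\delta_{j}^{m})$ is admissible for all $r$ and
$j$.

The integer $m$ does not depend on $r$ or $j$. We can therefore choose
$r=2^{2m}$. Put $\Delta=\Delta_{r}$ and, for $J\subseteq\{0,\ldots,r-1\}$,
put $\delta_{J}=\prod_{j\in J}\delta_{j}$. We claim that, for
$0\leq k\leq2m$ and $|J|=2^{k}$, the pair
$$\big((\Delta/\delta_{J})^{2^{k}},\ \delta_{J}^{\,2^{k-1}(2m-k)}\big)$$
is admissible. For $k=0$ this has just been shown. Suppose that it holds
for some $k<2m$, and let $J$ be a disjoint union of two sets of size
$2^{k}$. Rule (R3), applied to the two corresponding pairs, gives the
admissible pair
$$\big((\Delta/\delta_{J})^{2^{k+1}}\delta_{J}^{\,2^{k}},\
\delta_{J}^{\,2^{k}(2m-k)}\big).$$
Cancelling $\delta_{J}^{2^{k}}$ we obtain the claim for $k+1$. For $k=2m$
the claim says that $(1,1)$ is admissible. So $K[H]$ has a $G$-full unit,
and such a unit is not trivial.
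\end{proof}

The reduction to groups with $A^{G}=\{1\}$ is known (see \cite{farkas}).
We include the short argument.

\begin{lemma}\label{farkas}
The group $H$ maps onto $\Z$ if and only if $A^{G}\neq\{1\}$. If $H$ is
not poly-infinite cyclic, then it has a non-trivial subgroup that does not
map onto $\Z$.
\end{lemma}
\begin{proof}
The transfer $H\rightarrow A$ sends $a\in A^{G}$ to $a^{n}$. So $H$ maps
onto $\Z$ if $A^{G}\neq\{1\}$. Conversely, an epimorphism
$H\rightarrow\Z$ is non-zero on some $a\in A$, and hence on
$\nu_{G}(a)\in A^{G}$. If $H$ is not poly-infinite cyclic and maps onto
$\Z$, then the kernel is not poly-infinite cyclic either. The second
statement thus follows by induction on the Hirsch length.
\end{proof}

We are ready for the main theorem.

\begin{theorem}\label{main}
Let $H$ be a finitely generated torsion-free group with an abelian normal
subgroup of index $2^{i}3^{j}$, and let $K$ be any field. The following
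conditions are equivalent.
\begin{enumerate}
\item $H$ is poly-infinite cyclic.
\item $K[H]$ has only trivial units.
\item $\Z[H]$ has only trivial units.
\item The unit group of $K[H]$ has no non-abelian free subgroup.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{known}, (1) implies (2) and (3). Suppose that (1) fails.
By Lemma~\ref{farkas}, $H$ has a subgroup that satisfies the assumptions
of Proposition~\ref{unit}. So (2) fails, for every field. In particular
$\Q[H]$ has a non-trivial unit $u$. Let $u_{1},v_{1}\in\Z[H]$ be rational
multiples of $u$ and $u^{-1}$, each with coprime coefficients. Then
$u_{1}v_{1}=v_{1}u_{1}$ is an integer. No prime $p$ divides it, because
$\F_{p}[H]$ is a domain. Hence $u_{1}$ is a non-trivial unit of $\Z[H]$,
and (3) fails.

The trivial units form an abelian-by-finite group, so (2) implies (4).
Conversely, let $u$ be a non-trivial unit of $K[H]$. As $K[A]$ has only
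trivial units, $\supp(u)$ has at least two elements. Suppose that
$\gr(H,u)$ is solvable-by-finite. By Lemma~\ref{solv} it has an abelian
normal subgroup $B$ of finite index. Since $G$ acts faithfully on
$A\cap B$, the centralizer of $A\cap B$ in $D$ is $L$. So $B\subseteq L$.
For $a\in A\cap B$ we get $uau^{-1}\in L$, and thus $\sigma(a)=uau^{-1}$
for all $\sigma\in\supp(u)$. This contradicts the faithfulness of the
action. So the finitely generated linear group $\gr(H,u)$ is not
solvable-by-finite. By the Tits alternative \cite{tits} it contains a
non-abelian free group.
\end{proof}

For metacyclic holonomy groups a single commutator suffices, and no
restriction on the primes is needed.

\begin{theorem}\label{meta}
Let $H$ be a finitely generated torsion-free group that is an extension of
an abelian group by a finite metacyclic group. Let $K$ be a field that has
positive characteristic or contains all roots of unity. Then $K[H]$ has
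only trivial units if and only if $H$ is poly-infinite cyclic.
\end{theorem}
\begin{proof}
By Theorem~\ref{known} and Lemma~\ref{farkas}, it is enough to find a
non-trivial unit when $H\neq\{1\}$, $A^{G}=\{1\}$ and $G=CC'$, with $C$
and $C'$ cyclic. Choose non-trivial $g,h\in H$ whose images generate $C$
and $C'$, and put $x=g^{n}$, $y=h^{n}$. Then $x$ is central in $R=R_{C}$
and $y$ is central in $R'=R_{C'}$. As $A^{G}=\{1\}$, the elements $x$ and
$y$ are independent, and $gh\neq hg$. The maps $\nu_{C}\nu_{C'}$ and
$\nu_{C'}\nu_{C}$ both send $a$ to $\nu_{G}(a)^{|C\cap C'|}=1$. So
$\nu_{C}(y)=\nu_{C'}(x)=1$, and therefore
$$(gy^{k})^{n}=x,\qquad(hx^{k})^{n}=y\qquad\text{for all }k\in\Z.$$

In characteristic $p$, put $\lambda=\zeta=1$ and $k=2p$. Otherwise choose
$\lambda\in K$ with $\lambda^{4n^{2}}=-1$, and put $\zeta=\lambda^{-4n}$
and $k=4$. In both cases
$$1-\zeta t^{k}=f_{1}f_{2}f_{3},\qquad f_{1}=\lambda^{n}-t,\qquad
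f_{2}=\lambda^{n}-\zeta^{n}t,$$
where $f_{3}$ is a non-constant polynomial with non-zero constant term.
Put $\alpha_{i}=f_{i}(x)$, $\beta_{i}=f_{i}(y)$ and
$$u_{0}=(\lambda-g)^{-1}(\lambda-\zeta gy^{k}),\qquad
v_{0}=(\lambda-h)^{-1}(\lambda-\zeta hx^{k}).$$
Then
$$u_{0}-1=(\lambda-g)^{-1}g\,(1-\zeta y^{k}),\qquad
u_{0}^{-1}-1=-(\lambda-\zeta gy^{k})^{-1}g\,(1-\zeta y^{k}).$$
Here $(\lambda-g)^{-1}\in\alpha_{1}^{-1}R$ and
$(\lambda-\zeta gy^{k})^{-1}\in\alpha_{2}^{-1}R$. Similar formulas hold for
$v_{0}$. With $\gamma=\alpha_{1}\beta_{1}$, $u=\gamma u_{0}\gamma^{-1}$ and
$v=\gamma v_{0}\gamma^{-1}$, we get
\begin{align*}
u-1&\in\alpha_{1}^{-1}\beta_{1}R\,\beta_{2}\beta_{3},&
u^{-1}-1&\in\alpha_{2}^{-1}\beta_{1}R\,\beta_{2}\beta_{3},\\
v-1&\in\beta_{1}^{-1}\alpha_{1}R'\alpha_{2}\alpha_{3},&
v^{-1}-1&\in\beta_{2}^{-1}\alpha_{1}R'\alpha_{2}\alpha_{3}.
\end{align*}
Let $I$ be the left ideal $K[H]\alpha_{3}\beta_{3}$. The $\alpha_{i}$
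commute with $R$ and the $\beta_{i}$ commute with $R'$. Hence
$(u-1)(v^{-1}-1)\in I$ and
$(v-1)(u^{-1}-1)\in\alpha_{1}K[H]\alpha_{3}\beta_{3}\beta_{2}$. Also
$u\alpha_{1}\in K[H]$ and $\alpha_{3}\beta_{3}\beta_{2}v^{-1}\in I$. From
the identity
$$[u,v]-1=u(v-1)(u^{-1}-1)v^{-1}-(u-1)(v^{-1}-1)$$
it follows that $[u,v]\in1+I$. By symmetry $[v,u]\in1+I$. So $[u,v]$ is a
unit of $K[H]$.

Suppose that $[u,v]=cw$, with $c\in K^{*}$ and $w\in H$. As $cw-1\in I$
and $\alpha_{3}\beta_{3}$ is not a unit, we have $w\in A$, and both
$f_{3}(x)$ and $f_{3}(y)$ divide $cw-1$. Since $x$ and $y$ are
independent, this forces $cw=1$. So $u_{0}$ and $v_{0}$ commute. Because
$u_{0}$ also commutes with $x$, it commutes with
$(v_{0}-1)(1-\zeta x^{k})^{-1}=(\lambda h^{-1}-1)^{-1}$, and thus with $h$.
In the same way $h$, which commutes with $u_{0}$ and $y$, commutes with
$g$. This is a contradiction.
\end{proof}

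We now return to monoids of IG-type.

\begin{corollary}\label{ig}
Let $S\subseteq M\rtimes G$ be a finitely generated monoid of IG-type such
that $SS^{-1}$ is torsion-free. Suppose that $|G|=2^{i}3^{j}$ and $K$ is
any field, or that $G$ is metacyclic and $K$ is as in Theorem~\ref{meta}.
The following conditions are equivalent.
\begin{enumerate}
\item $SS^{-1}$ is poly-infinite cyclic.
\item $K[SS^{-1}]$ has only trivial units.
\item If $\alpha,\beta\in K[S]$ and $\alpha\beta\in S$, then $\alpha$ and
$\beta$ are scalar multiples of elements of $S$.
\end{enumerate}
If $S$ is the monoid of I-type of a solution $(X,r)$ with permutation
group $G$, then these conditions hold if and only if $(X,r)$ is a
multipermutation solution.
\end{corollary}
\begin{proof}
The kernel of the projection $SS^{-1}\rightarrow G$ is abelian. So (1) and
(2) are equivalent by Theorems~\ref{main} and~\ref{meta}. Elements
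$\alpha,\beta$ as in (3) are units of the domain $K[SS^{-1}]$, so (2)
implies (3). Conversely, for a unit $u$ there is a central element $z$ of
$S$ with $zu,zu^{-1}\in K[S]$, and the product of these is $z^{2}\in S$.
The last statement follows from Theorem~\ref{mp}.
\end{proof}

Two examples illustrate the range of Theorem~\ref{main}. The first one
answers the existence question in the problem posed at the end of
\cite{dietzel}.

\begin{example}
Let $H$ be the structure group of a solution $(X,r)$ with $|X|\leq8$ that
is not a multipermutation solution. Then $\Z[H]$ has non-trivial units,
and so does $K[H]$ for every field $K$. This includes the eight solutions
for which $H$ does not contain $P$.
\end{example}
\begin{proof}
By \cite[Theorem 4.7]{alv}, $H$ contains $P$ unless $(X,r)$ is one of
eight solutions of size $8$. These are tabulated in \cite{alv,dietzel}. If
$H$ contains $P$, then Theorem~\ref{main} applies to that subgroup. For
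each of the eight exceptions, the table shows that the retraction relation
has four classes of size two. The permutation group preserves this
partition. So it embeds in $\Sym_{2}\wr\Sym_{4}$, a group of order
$2^{7}\cdot3$. Now apply Theorems~\ref{mp} and~\ref{main}.
\end{proof}

For every prime $\ell$ there is a group $H_{\ell}$ with holonomy group
$(\Z/\ell\Z)^{2}$ that does not map onto $\Z$ \cite{hs}. One can take
$H_{2}=P$. By Theorem~\ref{meta}, all these groups are counterexamples to
the unit conjecture over $\C$ and in every positive characteristic. For
odd $\ell$ they do not contain $P$. The second example shows that the
supports of non-trivial units can be forced to generate groups that need
arbitrarily many generators.

\begin{example}\label{many}
Let $\ell\in\{2,3\}$ and $r\geq2$. There is a torsion-free group $H$ with
holonomy group $V=(\Z/\ell\Z)^{r}$ such that $\Z[H]$ and all group
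algebras $K[H]$ have non-trivial units, while every subgroup generated by
fewer than $r$ elements satisfies the unit conjecture over every field.
\end{example}
\begin{proof}
Let $H_{\ell}/A_{\ell}$ be the holonomy group of $H_{\ell}$, and let $\Pi$
be the set of all epimorphisms $V\rightarrow H_{\ell}/A_{\ell}$. Put
$$H=\{(v,(h_{\pi})_{\pi\in\Pi})\in V\times H_{\ell}^{\Pi}\mid
h_{\pi}A_{\ell}=\pi(v)\text{ for all }\pi\in\Pi\}.$$
The maps in $\Pi$ separate the points of $V$, so $H$ is torsion-free. It
is an extension of $A_{\ell}^{\Pi}$ by $V$, and $V$ acts faithfully and
without non-trivial fixed points. Hence $H$ does not map onto $\Z$, and
Theorem~\ref{main} yields non-trivial units.

Let $H'$ be a non-trivial subgroup whose image $V'$ in $V$ is proper. We
show that $H'$ maps onto $\Z$. This is clear if $V'=0$. Otherwise choose
$\pi\in\Pi$ such that $\pi(V')$ has order $\ell$, and let $H''$ be the
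projection of $H'$ on the factor indexed by $\pi$. For
$g\in H''\setminus A_{\ell}$, the element $g^{\ell}$ of $A_{\ell}$ is
non-trivial and central in $H''$. By Lemma~\ref{farkas}, $H''$ maps onto
$\Z$, and hence so does $H'$. A subgroup generated by fewer than $r$
elements has a proper image in $V$, and so do all of its subgroups. By
Lemma~\ref{farkas} it is poly-infinite cyclic, and Theorem~\ref{known}
applies.
\end{proof}

\begin{remark}
Apart from the solvability of $G$, the restriction to the primes $2$ and
$3$ in Theorem~\ref{main} is used only in Lemma~\ref{key}. We do not know
whether that lemma holds for primes $\ell\geq5$. If it does, then the
proof above gives Theorem~\ref{main} for all solvable holonomy groups, and
thus for the structure groups of all finite solutions.
\end{remark}

\end{document}
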